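\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\z}{{\mathfrak z}}
\newcommand{\spn}{{\mathfrak{sp}}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\sT}{\sqrt{\mathrm{Td}}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Characteristic classes of deformations of holomorphic symplectic
structures, and manifolds which cannot be quantized}
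\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a connected complex manifold of dimension $2n$ with a holomorphic
symplectic form $\omega$. A deformation quantization of $M$, or a
\emph{deformation} for short, is a sheaf of $\C[[\hbar]]$-algebras which
reduces to $\OO_M$ modulo $\hbar$ and is locally $\OO_M[[\hbar]]$ with a
product
$$
f*g=fg+\sum_{k\ge1}\hbar^kB_k(f,g),\qquad
f*g-g*f=\frac{\hbar}{2\pi i}\{f,g\}+O(\hbar^2).
$$
As in \cite{NT}, the $B_k$ and the coefficients of the transition maps are
holomorphic (bi)differential operators. Every deformation has a characteristic
class
$$
\theta\in\hbar^{-1}\omega+H^2(M,\C)[[\hbar]].
$$
This paper is about two questions: whether deformations exist, and which
classes $\theta$ occur.

For real symplectic manifolds every class occurs \cite{Fe}. A holomorphic
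symplectic manifold can always be quantized by an algebroid stack
\cite{Ko}, \cite{PS}, but gluing a sheaf of algebras meets obstructions in
$H^2(M,\OO_M)$. Nest and Tsygan \cite[Theorem 1.3]{NT} treated the case when
the maps
\begin{equation}\label{adm}
H^i(M,\C)\to H^i(M,\OO_M),\qquad i=1,2,
\end{equation}
are surjective. Then deformations exist and are determined by $\theta$, and
the classes which occur are
\begin{equation}\label{graph}
\theta=\hbar^{-1}\omega+\sum_{k\ge0}\hbar^k
\bigl(\alpha_k+\tau_k(\alpha_0,\dots,\alpha_{k-1})\bigr).
\end{equation}
Here the $\alpha_k$ are arbitrary elements of the Hodge subspace
$F^1H^2(M,\C)$, and the $\tau_k$ are recursively defined nonlinear maps to a
complement of it. The same hypothesis is made by Bezrukavnikov and Kaledin
\cite{BK} for algebraic varieties, and in the recent extension \cite{LYY} to
transverse holomorphic structures.

The first correction in (\ref{graph}) is a Rozansky--Witten class
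\cite[Section 5.3]{BGNT}. Bezrukavnikov and Kaledin ask for a description of
the whole set (\ref{graph}), and hope that it is at most quadratic.
Baranovsky \cite{Ba} deduced from the index theorem of \cite{BNT} that, on any
$M$, the class $\sT(M)\,e^\theta$ vanishes in degrees above $2n$. Here
$\sT(M)=1+c_2(M)/24+\cdots$ is the square root of the Todd class. As far as we
know, the set (\ref{graph}) has not been computed even for a K3 surface, and no
holomorphic symplectic manifold without deformations has been exhibited.

\medskip

We replace (\ref{adm}) by the following condition:
\begin{equation}\label{S}
H^2(M,\OO_M)\to H^{2n+2}(M,\C),\quad o\mapsto[\omega^n\wedge o],
\quad\mbox{is injective.}
\end{equation}
It holds in the following cases.
\begin{itemize}
\item \emph{Compact K\"ahler manifolds.}\\
For compact $M$, Serre duality shows that (\ref{S}) is equivalent to the
surjectivity of $H^{2n-2}(M,\C)\to H^{2n-2}(M,\OO_M)$. This holds whenever the
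Hodge spectral sequence degenerates.
\item \emph{Surfaces.}\\
For compact surfaces use the same equivalence. For noncompact ones
$H^2(M,\OO_M)=0$ by \cite{Siu}.
\item \emph{Compact fourfolds satisfying (\ref{adm}) for $i=2$.}\\
Here the two conditions coincide.
\item \emph{The compact sixfolds $X_k$ of Section \ref{compact}.}\\
None of them satisfies (\ref{adm}) for $i=2$. The first one has a deformation
and the others have none.
\end{itemize}

Our first result is a converse to Baranovsky's theorem.

\begin{theorem}\label{main}
Suppose that $M$ satisfies (\ref{S}). An element
$\theta\in\hbar^{-1}\omega+H^2(M,\C)[[\hbar]]$ is the characteristic class of
a deformation if and only if
\begin{equation}\label{eq}
\bigl(\sT(M)\,e^\theta\bigr)_{2n+2}=0\quad\mbox{in }H^{2n+2}(M,\C)((\hbar)).
\end{equation}
\end{theorem}

If moreover (\ref{adm}) is surjective for $i=1$, then $\theta$ determines the
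deformation \cite[Section 5.2]{NT}, so the solutions of (\ref{eq}) classify
deformations up to isomorphism.

For compact K\"ahler manifolds the equation can be solved. Recall that a finite
\'etale cover of such an $M$ is a product $T\times M_1\times\dots\times M_r$
of a torus $T$ of dimension $2g$ and irreducible symplectic manifolds $M_j$
\cite{Be}. On an irreducible symplectic manifold $N$ of dimension $2m$ one has
$\int_N\sT(N)>0$ \cite{HS} and
\begin{equation}\label{nieper}
\int_N\sT(N)\,e^\gamma=(1+\lambda(\gamma))^m\int_N\sT(N),
\qquad\gamma\in H^2(N,\C),
\end{equation}
where $\lambda$ is a positive multiple of the Beauville--Bogomolov form $q$
\cite{Ni}.

\begin{theorem}\label{kahler}
Let $M$ be compact K\"ahler, and let $\theta_T+\theta^{(1)}+\dots+\theta^{(r)}$
be the pullback of $\theta$ to $T\times M_1\times\dots\times M_r$. Then
$\theta$ is the characteristic class of a deformation of $M$ if and only if
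$$
\theta_T^{\,g+1}=0\qquad\mbox{and}\qquad\lambda(\theta^{(j)})=-1
\quad\mbox{for all }j.
$$
If $M$ is irreducible and $\sum\hbar^k\alpha_k=a\omega+\beta$ with
$a\in\C[[\hbar]]$ and $\beta\in H^{1,1}(M)[[\hbar]]$, then
\begin{equation}\label{tau}
\sum_k\hbar^k\tau_k=-\frac{\hbar\,(1+\lambda(\beta))}
{2(1+\hbar a)\,\lambda(\omega,\overline\omega)}\;\overline\omega .
\end{equation}
\end{theorem}

So in the irreducible case the answer to the question of \cite{BK} is a
quadric. It is $\int\theta^2=-2$ for a K3 surface. By the values of $\lambda$
found in \cite{Ni}, it is $q(\theta)=-(n+3)/2$ for the deformation type of the
Hilbert scheme of $n$ points on a K3 surface, and $q(\theta)=-(n+1)/2$ for the
generalized Kummer type of dimension $2n$. The constant class
$\hbar^{-1}\omega$, called canonical in \cite{BK}, occurs on a compact K\"ahler
manifold if and only if that manifold is finitely covered by a torus.

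One would most like to have the existence of deformations with no hypothesis at
all. We show that this statement is false. For compact K\"ahler manifolds,
neither compactness nor the K\"ahler condition can be dropped.

\begin{theorem}\label{none}
{\rm (a)} For every $n\ge2$ there is a noncompact K\"ahler holomorphic
symplectic manifold of dimension $2n$ which has no deformation.

{\rm (b)} For every $n\ge3$ there is a compact holomorphic symplectic manifold
of dimension $2n$ which has no deformation. For $n=3$ it can be chosen so that
(\ref{adm}) is surjective for $i=1$.

{\rm (c)} Every holomorphic symplectic surface has a deformation, so the bound
in {\rm (a)} is sharp.
\end{theorem}

The main tool is the Gelfand--Fuks map, applied to connections which are flat
only up to a finite order. It shows that $\omega^n$ times the obstruction to
the next step of Fedosov's recursion is a Taylor coefficient of (\ref{eq}).
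This is an analogue of the semiregularity argument for sheaves \cite{BF}. The
examples rest on the fact that the equation $\int\theta^2=-2$ is not
homogeneous. We construct manifolds in which the topology forces the class on
one K3 surface to have four times the square of the class on another.

\begin{remark}
\begin{em}
We do not know whether there is a compact example of dimension four, or an
example which is an algebraic variety. When (\ref{S}) fails we do not describe
the set of characteristic classes in general. Equation (\ref{eq}) is then not
sufficient: on the product of a K3 surface and a ball it is vacuous, but
Lemma \ref{tube} gives a constraint.
\end{em}
\end{remark}

\section{Formal deformations}

\subsection{The Weyl bundle and Fedosov connections}

Let ${\mathbb W}=\C[[y_1,\dots,y_{2n},\hbar]]$ with the Moyal product. Give
$y_a$ weight $1$ and $\hbar$ weight $2$. Under the commutator,
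$$
\g=\hbar^{-1}{\mathbb W}=\prod_{j\ge-2}\g_j
$$
is a Lie algebra graded by weight. Its centre is $\z=\hbar^{-1}\C[[\hbar]]$,
whose elements we call scalars. The elements $\hbar^{-1}y_ay_b$ span
$\spn=\spn(2n,\C)$.

Let $\mathcal P$ be the bundle of symplectic frames of $T^{1,0}M$. Let $L$ be
the space of smooth forms on $M$ with values in the associated bundle with
fibre $\g$, and $L^s$ its subspace of $s$-forms. We say that a $(p,q)$-form
with values in $\g_j$ has \emph{degree} $p+j$. We write $x_m$ for the part of
degree $m$ of $x\in L$, and $L_{\ge m}$ for the forms with no part of degree
less than $m$. The bracket adds degrees.

Let $A_{-1}$ be the tautological holomorphic $\g_{-1}$-valued one-form. It has
degree $0$, and $\mathrm{ad}\,A_{-1}$ is the Koszul differential up to sign.
We fix the sign of the Poisson bracket so that
$\frac12[A_{-1},A_{-1}]=2\pi i\,\hbar^{-1}\omega$. The differential
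$$
D=\dbar+\mathrm{ad}\,A_{-1}
$$
preserves the degree. The next lemma is in \cite[Section 5.3]{NT}.

\begin{lemma}\label{koszul}
The cohomology of $(L,D)$ vanishes in odd degree $m$. In degree $m=2l\ge0$ it is
$\hbar^lH^*(M,\OO_M)$, represented by scalar forms of type $(0,*)$.
\end{lemma}
\emph{Proof.} By the formal Poincar\'e lemma, the cohomology of
$\mathrm{ad}\,A_{-1}$ consists of the scalar forms of type $(0,*)$. \qed

Fix a symplectic connection $\nabla_0$ on $T^{1,0}M$ whose $(0,1)$-part is
$\dbar$.

\begin{definition}
\begin{em}
A \emph{connection of Fedosov type} is a $\g$-valued connection
$$
\nabla=\nabla_0+A,\qquad A=A_{-1}+r,\qquad r\in L^1_{\ge0},
$$
in which $r_0$ is scalar. It is a \emph{Fedosov connection} if its curvature
$F\in L^2_{\ge0}$ is scalar.
\end{em}
\end{definition}

For $x\in L_{\ge m}$ one has $\nabla x\in Dx_m+L_{\ge m+1}$. We use the
following result, which needs no hypothesis on $M$.

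\begin{theorem}[{\cite[Section 5]{NT}, \cite[Section 2]{BNT}}]
The flat sections of the Weyl bundle for a Fedosov connection form a
deformation of $M$, and every deformation is isomorphic to one of these. The
class $\theta=[F/2\pi i]$ depends only on the isomorphism class of the
deformation.
\end{theorem}

Our normalization differs from that of \cite{NT} by the factor $2\pi i$ and by
a rescaling of $\hbar$. The class $\theta$ is compatible with restriction to
open sets. The sum of Fedosov connections on two manifolds is a Fedosov
connection on their product, and the classes add.

The following is a variant of the uniqueness argument in \cite{NT}.

\begin{lemma}\label{compare}
Suppose that $H^1(M,\OO_M)=0$. If two characteristic classes satisfy
$\theta-\theta'=\hbar^k\beta+O(\hbar^{k+1})$, then $\beta$ maps to zero in
$H^2(M,\OO_M)$.
\end{lemma}
\emph{Proof.} Let $\nabla$, $\nabla'$ be the Fedosov connections. After adding
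an element of $\Omega^1(M)[[\hbar]]$ to $\nabla'$, we may assume that
$F-F'=2\pi i\,\hbar^k\beta+O(\hbar^{k+1})$, where $\beta$ now denotes a closed
form. Then $F-F'\in L_{\ge2k}$.

Suppose that $r=\nabla-\nabla'$ lies in $L_{\ge m}$, as it does for $m=0$. Then
$(F-F')_m=Dr_m$. If $m<2k$, Lemma \ref{koszul} gives $r_m=Dx$ with $x\in L^0$ of
degree $m$, and $x$ is scalar if $m=0$. The gauge transformation generated by
$x$ changes $\nabla'$ by $\nabla'x$ modulo $L_{\ge m+1}$ and does not change the
scalar form $F'$. So we can increase $m$ until $m=2k$. At that point
$2\pi i\,\hbar^k\beta^{0,2}=Dr_{2k}$, and $\beta^{0,2}$ is $\dbar$-exact by
Lemma \ref{koszul}. \qed

\subsection{The Gelfand--Fuks map for curved connections}

Put $\h=\spn\oplus\z$. Let $\pr:\g\to\h$ be the projection which keeps the
monomials $\hbar^k$ and $\hbar^{-1}y_ay_b$ and kills all the others. It is
$\h$-equivariant and preserves weights. Put
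$$
C(u,v)=[\pr\,u,\pr\,v]-\pr[u,v].
$$
For $(X,z)\in\h$, let $P_k(X,z)\in\C((\hbar))$ be the homogeneous term of order
$k$ in the Taylor series of
$$
\det\Bigl(\frac{X/2}{\sinh(X/2)}\Bigr)^{1/2}e^z .
$$
The Chern--Weil construction gives cocycles $\chi_k=P_k(C,\dots,C)$ in the
relative Lie algebra complex $C^*(\g,\h;\C((\hbar)))$. Cochains are
$\C$-multilinear and the coefficients are trivial. We use the index theorem
only through the following statement.

\begin{theorem}[{\cite{BNT}, \cite[Lemma 3.4]{Ba}}]\label{index}
For $k>n$ the cocycle $\chi_k$ is a coboundary.
\end{theorem}

Baranovsky deduces this from the formal Riemann--Roch theorem, using that the
unit of ${\mathbb W}$ is a cycle of the negative cyclic complex. Sign
conventions for the characteristic class vary, but replacing $z$ by $-z$ only
multiplies $P_k$ by $(-1)^k$.

For $k>n$ write $\chi_k=\partial\Phi_k$. Both $\chi_k$ and $\partial$ preserve
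weights, so we may replace $\Phi_k$ by its weight-preserving component. Thus,
on homogeneous arguments, $\Phi_k$ takes a value whose weight is the sum of
their weights. We extend it by continuity.

Let $\nabla$ be a connection of Fedosov type, and let $\bA$ be its connection
form on $\mathcal P$. A relative $s$-cochain $\Phi$ gives a form
$\Phi(\bA)=\frac1{s!}\Phi(\bA,\dots,\bA)$ on $M$. From
$d\bA=F-\frac12[\bA,\bA]$ we get
$$
d\,\Phi(\bA)=(\partial\Phi)(\bA)+\frac1{(s-1)!}\Phi(F,\bA,\dots,\bA).
$$
In these expressions $\bA$ may be replaced by $A$, because $\Phi$ vanishes when
an argument lies in $\h$.

The $\h$-valued connection $\pr\,\bA$ has curvature $R=(R',da)$. Here $R'$ is
the curvature of a symplectic connection on $T^{1,0}M$, and
$a\in\Omega^1(M)[[\hbar]]$. Since $\frac12C(\bA,\bA)=R-\pr\,F$, we obtain for
$k>n$
\begin{equation}\label{trans}
P_k(R-\pr\,F)=d\,\Phi_k(\bA)-\frac1{(2k-2)!}\Phi_k(F,A,\dots,A).
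\end{equation}
If a closed form $\vartheta$ represents $\theta$, then Chern--Weil theory gives
\begin{equation}\label{cw}
\bigl[P_k(R',\,da-2\pi i\,\vartheta)\bigr]
=(-2\pi i)^k\bigl(\sT(M)\,e^\theta\bigr)_{2k}.
\end{equation}
For a Fedosov connection the last term of (\ref{trans}) vanishes. This gives
the known necessary condition.

\begin{corollary}[\cite{Ba}]\label{necessary}
If $\theta$ is the characteristic class of a deformation, then
$(\sT(M)e^\theta)_{2k}=0$ for all $k>n$.
\end{corollary}

\section{Characteristic classes of deformations}

\subsection{Construction of Fedosov connections}

Fix $\theta\in\hbar^{-1}\omega+H^2(M,\C)[[\hbar]]$ and a representative
$\vartheta=\hbar^{-1}\omega+\sum_{k\ge0}\hbar^k\vartheta_k$ with closed
$\vartheta_k$. For a connection of Fedosov type put $G=F-2\pi i\,\vartheta$.

\begin{proposition}\label{obstruction}
Suppose that $G\in L_{\ge2l}$ and $G_{2l}=2\pi i\,\hbar^lo$, where $l\ge0$ and
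$o$ is a $\dbar$-closed $(0,2)$-form. Then the coefficient of $\hbar^{l-n}$ in
$(\sT(M)e^\theta)_{2n+2}$ is $-[\omega^n\wedge o]/n!$.
\end{proposition}
\emph{Proof.} We take the coefficient of $\hbar^{l-n}$ in (\ref{trans}) with
$k=n+1$. A $(p,q)$-form times $\hbar^{l-n}$ has degree $p+2l-2n\le2l$. Hence
forms of degree greater than $2l$ do not contribute.

The forms $A$, $R$ and $\vartheta$ have only parts of degree $\ge0$, and
$\Phi_{n+1}$ and $P_{n+1}$ add degrees. In the last term of (\ref{trans}) we
can drop the scalar forms $\vartheta$ and $G_{2l}$ from $F$. What is left has
degree greater than $2l$, so this term does not contribute.

For the same reason we may replace $R-\pr\,F$ on the left by
$$
(R',\ z-2\pi i\,\hbar^lo),\qquad z=da-2\pi i\,\vartheta
=-2\pi i\,\hbar^{-1}\omega+O(1).
$$
Since $\partial P_k/\partial z=P_{k-1}$, the left side becomes
$$
\sum_{j=0}^{n+1}\frac{(-2\pi i\,\hbar^lo)^j}{j!}\,P_{n+1-j}(R',z).
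$$
The $j$-th term is $O(\hbar^{jl+j-n-1})$, so the terms with $j\ge2$ do not
contribute. The term with $j=1$ contributes
$(-2\pi i)^{n+1}\omega^n\wedge o/n!$. The term with $j=0$ is given by
(\ref{cw}). By (\ref{trans}) the sum of these two contributions is exact. \qed

\noindent\emph{Proof of Theorem \ref{main}.} Necessity is Corollary
\ref{necessary}. Assume (\ref{eq}). We construct by induction connections of
Fedosov type with $G\in L_{\ge m}$. For $m=0$ take $\nabla=\nabla_0+A_{-1}$.

\medskip
{\bf 1. Reduction to a scalar.} For $m=0$ the form
$G_0=-2\pi i\,\vartheta_0^{0,2}$ is already scalar and $\dbar$-closed. Let
$m\ge1$. The Bianchi identity and $d\vartheta=0$ give $\nabla G=0$, hence
$DG_m=0$. By Lemma \ref{koszul},
$$
G_m=Dx+2\pi i\,\hbar^{m/2}o,
$$
where $x\in L^1$ has degree $m$, the $(0,2)$-form $o$ is $\dbar$-closed, and the
second term is absent for odd $m$. Replacing $\nabla$ by $\nabla-x$ changes $G$
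by $-Dx$ modulo $L_{\ge m+1}$. This completes the step for odd $m$. For $m=2l$
we may now assume that $G_{2l}=2\pi i\,\hbar^lo$.

\medskip
{\bf 2. Vanishing of the obstruction.} By Proposition \ref{obstruction} and
(\ref{eq}), we have $[\omega^n\wedge o]=0$. By (\ref{S}), $o=\dbar b$ for some
$(0,1)$-form $b$. Replacing $\nabla$ by $\nabla-2\pi i\,\hbar^lb$ gives
$G\in L_{\ge2l+1}$.

\medskip
The corrections have increasing degrees. They converge to a Fedosov connection
with curvature $2\pi i\,\vartheta$. \qed

\begin{corollary}\label{test}
Let $M$ be compact, and let $\psi_1,\dots,\psi_s$ be closed $(2n-2)$-forms
whose $(0,2n-2)$-parts span $H^{2n-2}(M,\OO_M)$. Then $\theta$ is a
characteristic class if and only if $\int_M\sT(M)\,e^\theta\,\psi_j=0$ for all
$j$.
\end{corollary}
\emph{Proof.} Necessity is Corollary \ref{necessary}. Conversely, in step 2
above we get $\int\omega^n\wedge o\wedge\psi_j=0$ for all $j$, so $o$ is
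$\dbar$-exact by Serre duality. \qed

\subsection{Example: surfaces}

\emph{Proof of Theorem \ref{none}(c).} Every surface satisfies (\ref{S}), and
(\ref{eq}) reads
$$
\theta^2+c_2(M)/12=0\quad\mbox{in }H^4(M,\C)((\hbar)).
$$
If $M$ is noncompact, this group is zero. If $M$ is compact, then
$\int\omega\wedge\overline\omega\ne0$, and
$\theta=\hbar^{-1}\omega+t\hbar\,\overline\omega$ is a solution for a suitable
$t\in\C$. \qed

For a K3 surface $\int c_2=24$, so the equation is $\int\theta^2=-2$.

\subsection{Example: compact K\"ahler manifolds}

\emph{Proof of Theorem \ref{kahler}.} For a compact K\"ahler holomorphic
symplectic manifold $Y$, let $Q(Y)$ be the set of characteristic classes. By
(\ref{graph}), forgetting the $(0,2)$-part maps $Q(Y)$ bijectively onto
$\hbar^{-1}\omega+F^1H^2(Y,\C)[[\hbar]]$.

Let $Y$ be irreducible. Corollary \ref{necessary} in the top degree and
(\ref{nieper}) show that $\lambda(\theta)=-1$ on $Q(Y)$. For
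$\theta=(\hbar^{-1}+a)\omega+\beta+t\overline\omega$ this equation reads
$$
2(\hbar^{-1}+a)\,t\,\lambda(\omega,\overline\omega)+\lambda(\beta)=-1 .
$$
For given $a$ and $\beta$ it has exactly one solution $t$. Hence $Q(Y)$ is the
whole quadric, and (\ref{tau}) holds.

For the torus, Theorem \ref{main} says that $Q(T)$ is given by
$\theta_T^{\,g+1}=0$.

Let $\widetilde M=T\times M_1\times\dots\times M_r$. Its second cohomology is
the sum of those of the factors. Sums of Fedosov connections give
$$
Q(T)\times Q(M_1)\times\dots\times Q(M_r)\subset Q(\widetilde M).
$$
Both sides map bijectively onto
$\hbar^{-1}\omega+F^1H^2(\widetilde M,\C)[[\hbar]]$, so they are equal.

Finally, pullback from $M$ to $\widetilde M$ is injective in cohomology and
preserves $\sT$. By Theorem \ref{main}, $\theta$ lies in $Q(M)$ if and only if
its pullback lies in $Q(\widetilde M)$. \qed

\section{Manifolds without deformations}

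\subsection{K\"ahler examples}

Fix $n\ge2$, and give $\C^{2n-2}$ its standard symplectic form.

\begin{lemma}\label{tube}
Let $(S,\omega_S)$ be a K3 surface and $U\subset\C^{2n-2}$ a ball. The
characteristic class of any deformation of $S\times U$ satisfies
$\int_S\theta^2=-2$.
\end{lemma}
\emph{Proof.} Regard $\theta$ as a class on $S$. Since $\omega_S^2=0$, the
series
$$
t=-\frac{2+\int_S\theta^2}{2\int_S\theta\,\overline\omega_S}
$$
lies in $\C[[\hbar]]$. The class $\theta'=\theta+t\overline\omega_S$ has square
$-2$. So it is the class of a deformation of $S$, and therefore of a deformation
of $S\times U$. We have $H^1(S\times U,\OO)=0$, and $\overline\omega_S$ is
nonzero in $H^2(S\times U,\OO)$. By Lemma \ref{compare}, $t=0$. \qed

Let $N$ be the minimal resolution of $\C^2/\pm1$, with the symplectic form
induced by $dz_1\wedge dz_2$.

\begin{lemma}\label{curve}
A smooth rational curve in a holomorphic symplectic surface has a neighbourhood
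$Y$ which is symplectically isomorphic to a neighbourhood of the exceptional
curve in $N$, retracts onto the curve, and satisfies $H^1(Y,\OO)=0$.
\end{lemma}
\emph{Proof.} The curve has self-intersection $-2$, so it contracts to a
singularity isomorphic to $(\C^2,0)/\pm1$ \cite[Chapter III]{BHPV}. By Hartogs'
theorem the form lifts to an invariant symplectic form near $0\in\C^2$. By the
equivariant Darboux theorem this form is standard in suitable coordinates. Let
$Y$ be the resolution of the quotient of a small ball. Then $H^1(Y,\OO)=0$
because the singularity is rational. \qed

\noindent\emph{Proof of Theorem \ref{none}(a).}

\medskip
{\bf 1. Gluing surfaces along a graph.} Consider a finite connected graph in
which no edge joins a vertex to itself. Suppose that holomorphic symplectic
surfaces $Y_v$ and $Y_e$ are attached to its vertices and edges, together with
symplectic open embeddings $Y_e\to Y_v$ for both ends $v$ of each edge $e$.

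In $\C^{2n-2}$ choose balls $U_v$ with centres $u_v$ and disjoint closures.
Choose disjoint connected open sets $U_e$ such that $U_e$ meets $U_v$ exactly
when $v$ is an end of $e$. Glue the products $Y_v\times U_v$ and
$Y_e\times U_e$ along the maps
$$
Y_e\times(U_e\cap U_v)\to Y_v\times U_v .
$$
The result $M'$ has a submersion $p$ to $\C^{2n-2}$. Each fibre of $p$ lies in
one of the open pieces, so $M'$ is Hausdorff. The product symplectic forms
agree on the overlaps. For a cycle in $Y_e$, its images in $Y_v\times\{u_v\}$
for the two ends $v$ are homologous in $M'$.

\medskip
{\bf 2. The graph.} Let $E=\C/\Z[i]$ and $B=E\times E$. Let $\phi:B\to B$ be
multiplication by $1+i$, and let $S$ be the Kummer surface of $B$. Denote by
$S_1$ and $S_2$ the surface $S$ with the forms induced by $dz_1\wedge dz_2$ and
by $(2i)^{-1}dz_1\wedge dz_2$. Note that $\phi$ pulls the second form back to
the first. The graph has four vertices: $S_1$, $S_2$ and two copies $N_1$,
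$N_2$ of $N$.

The second projection of $B$ induces an elliptic fibration on $S$. It has four
singular fibres, each of the form $2C_0+C_1+C_2+C_3+C_4$ with smooth rational
components. The sixteen components of multiplicity one are the exceptional
curves of $S$. For $j=1,2$ and each of the twenty components, join $S_j$ to
$N_j$ by an edge, using Lemma \ref{curve}.

Let $(e_1,e_2)$ be the standard basis of $\Z[i]^2$, and consider the six bases
$$
(e_1,e_2),\ \ (ie_1,e_2),\ \ (e_1,ie_2),\ \ (ie_1,ie_2),\ \
(e_1,e_2+ie_1),\ \ (e_1+ie_2,e_2).
$$
Each basis $(u,v)$ gives a real torus $Z=(\R u+\R v)/(\Z u+\Z v)$ in $B$, and
the six classes $[Z]$ span $H_2(B,\C)$. The map $\phi$ is injective on $Z$.
Choose $x\in B$ with $2\phi(x)\notin\phi(Z)$. Then $x+Z$ and $\phi(x+Z)$ are
disjoint from their negatives. So a thin neighbourhood $Y_e$ of $x+Z$ embeds
symplectically in $S_1$ by the quotient map, and in $S_2$ by $\phi$ followed by
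the quotient map. We take $Y_e$ to be a product of two annuli in the
coordinates $(u,v)$, so that it is Stein. This gives six edges from $S_1$ to
$S_2$.

Every $Y_e$ retracts onto a closed surface, a sphere or a torus. Let
$M\subset M'$ be a connected relatively compact open set which contains the two
surfaces $S_j\times\{u_{S_j}\}$, and also chains realizing the homologies of
step 1 for these finitely many closed surfaces.

\medskip
{\bf 3. Nonexistence.} Let $\theta\in H^2(M,\C)((\hbar))$, and let
$\theta^{(j)}$ be its restriction to $S_j$. Let $\xi_j$ be the pullback of
$\theta^{(j)}$ to $H^2(B\setminus B[2])=H^2(B)$.

Because of the edges to $N_j$, the class $\theta^{(j)}$ takes the same value
$c_j$ on all twenty curves. Evaluating on a fibre, and splitting off the sixteen
exceptional curves, we get
$$
\int_{E\times0}\xi_j=6c_j,\qquad
\int_S(\theta^{(j)})^2=\frac12\int_B\xi_j^2-8c_j^2 .
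$$
The six tori give $\xi_1=\phi^*\xi_2$. The map $\phi$ has degree $4$ on $B$ and
degree $2$ on $E\times0$. Hence $\int\xi_1^2=4\int\xi_2^2$ and $c_1=2c_2$, so
$$
\int_S(\theta^{(1)})^2=4\int_S(\theta^{(2)})^2 .
$$
But $M$ contains the product of each $S_j$ with a small ball. If $\theta$ were
a characteristic class, both integrals would equal $-2$ by Lemma \ref{tube}.
Therefore $M$ has no deformation.

\medskip
{\bf 4. A K\"ahler metric.} The only linear relations among the classes of the
twenty curves say that the four singular fibres are equivalent, and each of
these fibres has total multiplicity $6$. So some rational divisor class on $S$
has degree $1$ on all twenty curves. It is ample on every fibre, and it becomes
ample after adding a large multiple of the fibre class. Let $\kappa$ be a
K\"ahler form in the resulting class.

Equip $S_1$ with $2\kappa$ and $S_2$ with $\kappa$. Equip $N_1$ and $N_2$ with
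K\"ahler forms of area $2$ and $1$ on the exceptional curve. Call these four
forms $\kappa_v$. For each edge $e$ with ends $v$, $v'$, the forms $\kappa_v$
and $\kappa_{v'}$ are cohomologous on $Y_e$. For the spheres this is clear. For
the tori it holds because $\phi^*=2$ on $H^{1,1}(B)$. Since $H^1(Y_e,\OO)=0$, we
can write $\kappa_{v'}=\kappa_v+i\partial\dbar f_e$ on $Y_e$, with $f_e$ real.

Choose a smooth function $\chi_e:U_e\to[0,1]$ equal to $0$ on $U_e\cap U_v$ and
to $1$ on $U_e\cap U_{v'}$. The forms $\kappa_v$ on $Y_v\times U_v$ and
$\kappa_v+i\partial\dbar(\chi_ef_e)$ on $Y_e\times U_e$ glue to a closed real
$(1,1)$-form on $M'$. On each fibre of $p$ it is a convex combination of
K\"ahler forms, so it is positive there. Adding a large multiple of the
pullback of the flat K\"ahler form of $\C^{2n-2}$ makes it positive on the
compact closure of $M$. \qed

\subsection{Compact examples}\label{compact}

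We use the degenerate twistor family of an elliptic K3 surface \cite{Ve}, and we
define complex structures by closed complex two-forms as in \cite{BDV}. The
relation of these families to Shafarevich--Tate twists, which underlies the
next lemma, is studied in \cite{AR}.

Let $\pi:S\to\PP^1$ be the elliptic K3 surface
$$
y^2+(1+t-t^2)xy+(t^2-t^3)y=x^3+(t^2-t^3)x^2 .
$$
Its section $s_0=(0,0)$ has order $7$. Let $\omega_S$ be a holomorphic
symplectic form on $S$. Let $\rho$ be the Fubini--Study form of total area $1$
on $\PP^1$; we use the same letter for its pullbacks.

\begin{lemma}\label{action}
There are a lattice $\Lambda\subset\C$ and an action $\mu\mapsto h_\mu$ of
$\Lambda$ on $S$ by diffeomorphisms such that
$$
\pi\circ h_\mu=\pi,\qquad h_\mu^*\omega_S=\omega_S+\mu\rho,\qquad
H^2(S,\C)^\Lambda=\C[\rho].
$$
\end{lemma}
\emph{Proof.}

{\bf 1. Translations.} The locus $S^\#$ where $\pi$ is a submersion is a family
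of commutative groups, and it acts holomorphically on $S$ over $\PP^1$
\cite[Section 10.2]{Liu}. So every $C^\infty$ section $s$ of $S^\#$ defines a
diffeomorphism $t_s$ of $S$, and $t_{s+s'}=t_st_{s'}$. The form $\omega_S$
identifies the Lie algebra bundle of $S^\#$ with $T^*\PP^1$. For a local smooth
$(1,0)$-form $\beta$ on $\PP^1$ we have
\begin{equation}\label{translate}
t_s^*\omega_S=\omega_S+\pi^*s^*\omega_S,\qquad(\exp\beta)^*\omega_S=d\beta .
\end{equation}
Indeed, near a smooth fibre there are a base coordinate $u$ and an additive
fibre coordinate $v$ with $\omega_S=dv\wedge du$. Both formulas are immediate
in these coordinates, and they extend by continuity.

{\bf 2. The lattice.} On holomorphic sections the kernel of $\exp$ is
$R^1\pi_*\Z\subset R^1\pi_*\OO_S\cong\Omega^1_{\PP^1}$
\cite[Section V.9]{BHPV}. Transcendental classes in $H^2(S,\Z)$ restrict to zero
on all fibres. By the Leray spectral sequence they give elements of
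$H^1(\PP^1,R^1\pi_*\Z)$. The images of these elements in
$H^1(\PP^1,\Omega^1)\cong H^2(S,\OO_S)\cong\C$ span it over $\R$.

Write a \v Cech cocycle for such an element as $\beta_a-\beta_b$, with smooth
$(1,0)$-forms $\beta_a$. The sections $\exp\beta_a$ glue to a section $s$, and
$s^*\omega_S=d\beta_a$ is a Dolbeault representative of the image of the
element. So there are sections $s_1$, $s_2$ for which the numbers
$\mu_j=\int s_j^*\omega_S$ are linearly independent over $\R$. Every two-form
on $\PP^1$ with integral zero is $d\beta$ for a $(1,0)$-form $\beta$. Adding
such sections $\exp\beta$ to the $s_j$, we arrange that
$s_j^*\omega_S=\mu_j\rho$.

{\bf 3. The invariants.} The translation $t_{s_0}$ is a symplectic automorphism
of order $7$. Its space of invariants $I\subset H^2(S,\R)$ has dimension $4$
\cite{Nik}. It contains the real and imaginary parts of $\omega_S$ and a
K\"ahler class, so $I^\perp$ is negative definite.

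Each $t_{s_j}$ preserves the volume form $\omega_S\wedge\overline\omega_S$ and
commutes with $t_{s_0}$. So it acts by an isometry on the definite lattice of
integral classes in $I^\perp$. Replacing $s_j$ by a multiple, we make this
action trivial. The class $[\rho]$ lies in $I$, and its orthogonal complement in
$I_\C$ is spanned by $\omega_S$, $\overline\omega_S$ and $\rho$. By
(\ref{translate}), the isometry $t_{s_j}^*$ is unipotent on this complement,
hence on $I_\C$, hence on $H^2(S,\C)$.

Put $\Lambda=\Z\mu_1+\Z\mu_2$, $h_{\mu_1}=t_{s_1}t_{s_0}$ and
$h_{\mu_2}=t_{s_2}$. The first two assertions follow from (\ref{translate}). Let
$\gamma$ be a $\Lambda$-invariant class. By the Jordan decomposition of
$h_{\mu_1}^*$, it lies in $I_\C$. It is orthogonal to
$h_\mu^*\omega_S-\omega_S=\mu\rho$, so
$\gamma=a\omega_S+b\overline\omega_S+c\rho$. Invariance gives
$a\mu+b\overline\mu=0$ for all $\mu\in\Lambda$, so $a=b=0$. \qed

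Let $\Lambda$ act on $S\times\C$ by $(x,z)\mapsto(h_\mu x,z-\mu)$. The quotient
$\mathcal S$ is a bundle over $\C/\Lambda$ with fibre $S$, and it maps to
$\PP^1$. The form $\sigma=\omega_S+z\rho$ descends to $\mathcal S$ and satisfies
\begin{equation}\label{sigma}
d\sigma=dz\wedge\rho,\qquad\sigma^2=\sigma\wedge\rho=0,\qquad
\sigma\wedge\overline\sigma=\omega_S\wedge\overline\omega_S .
\end{equation}
Let $\mathcal Y$ be the fibre product of two copies of $\mathcal S$ over
$\C/\Lambda$. Indices $1$ and $2$ will denote pullbacks from the two factors.

For an integer $k\ge1$, let $\mathcal Q\to\mathcal Y$ be a principal
$\R/\Z$-bundle with a real connection form $\eta_0$ such that
$d\eta_0=\rho_1+k\rho_2$. Let $y$ be the coordinate on another copy of $\R/\Z$,
and put
$$
X_k=\mathcal Q\times\R/\Z,\qquad\eta=\eta_0+i\,dy,\qquad
\Omega=\sigma_1+k\sigma_2+dz\wedge\eta .
$$
The manifold $X_k$ is compact, of real dimension $12$. By (\ref{sigma}),
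$\Omega$ is closed, it is a sum of three decomposable forms, and
$\Omega^3\wedge\overline\Omega^3$ vanishes nowhere. So the kernel of $\Omega$ in
the complexified tangent bundle has rank $6$, is involutive, and is
complementary to its conjugate. By the Newlander--Nirenberg theorem it defines
a complex structure, for which $\Omega$ is a holomorphic symplectic form. The
$(1,0)$-forms are spanned by $dz$, $\eta$ and the linear factors of $\sigma_1$
and $\sigma_2$. The forms $\rho_j$ have type $(1,1)$, because
$du\wedge\sigma=0$ for a holomorphic coordinate $u$ on $\PP^1$.

\begin{proposition}\label{Xk}
The manifold $X_k$ has a deformation if and only if $k=1$. For all $k$, it
satisfies (\ref{S}), and the map (\ref{adm}) is surjective for $i=1$ but not for
$i=2$.
\end{proposition}
\emph{Proof.}

{\bf 1. Topology.} By the Leray spectral sequence and Lemma \ref{action},
$H^1(\mathcal Y,\C)$ is spanned by $dz$, $d\overline z$, and
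$H^2(\mathcal Y,\C)$ is spanned by $\rho_1$, $\rho_2$, $dz\wedge d\overline z$.
Apply the Gysin sequence of $\mathcal Q$. The Euler class $\rho_1+k\rho_2$ is
nonzero, so $H^1(\mathcal Q)=H^1(\mathcal Y)$. The fibre integrals of the closed
form $\sigma_1+k\sigma_2+dz\wedge\eta_0$ and of its conjugate span
$H^1(\mathcal Y,\C)$. Hence $H^2(X_k,\C)$ is spanned by
\begin{equation}\label{basis}
\Omega,\quad\overline\Omega,\quad\rho_1,\quad dz\wedge d\overline z,\quad
dz\wedge dy,\quad d\overline z\wedge dy .
\end{equation}

Since $c_1(X_k)=0$, the class $\sT(X_k)$ is the square root of the
$\widehat A$-class of the real tangent bundle. That bundle is the sum of a
trivial bundle and two pullbacks of the vertical tangent bundle $T_v$ of
$\mathcal S$. As $\mathcal S$ has real dimension $6$, we get
$$
\sT(X_k)=(1+e_1)(1+e_2),
$$
where $e$ is a four-form on $\mathcal S$ representing $-p_1(T_v)/48$. It
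satisfies $\int_Se=1$ on every fibre.

\medskip
{\bf 2. Nonexistence for $k\ge2$.} By (\ref{sigma}), the forms
$$
\psi_j=\overline\sigma_j\wedge d\overline z\wedge dy,\qquad j=1,2,
$$
are closed. Express $\theta\in\hbar^{-1}\Omega+H^2(X_k,\C)[[\hbar]]$ through
(\ref{basis}), and let $a$, $b$, $c$ be the first three coefficients. Then
$a\in\hbar^{-1}+\C[[\hbar]]$, so $a\ne0$. Modulo multiples of $d\overline z$ and
$dy$,
$$
\theta\equiv\gamma_1+\gamma_2+a\,dz\wedge\eta_0,
$$
where $\gamma_1=a\sigma_1+b\overline\sigma_1+c\rho_1$ and
$\gamma_2=k(a\sigma_2+b\overline\sigma_2)$.

A nonzero form of top degree on $X_k$ must contain $\eta_0$. So only the term
linear in $a\,dz\wedge\eta_0$ contributes to $\int\sT(X_k)\,e^\theta\psi_j$. This
term contains $dz\wedge\eta_0\wedge d\overline z\wedge dy$, and its other
factors are integrated over the fibres $S\times S$ of $\mathcal Y$. Put
$w=\int_S\omega_S\wedge\overline\omega_S>0$. Using (\ref{sigma}) we find, with a
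constant $K\ne0$,
\begin{equation}\label{two}
\begin{aligned}
\int\sT(X_k)\,e^\theta\psi_1
&=Ka\int_S\gamma_1\overline\sigma\cdot\int_S\Bigl(e+\frac{\gamma_2^2}2\Bigr)
=Ka^2w\,(1+k^2abw),\\
\int\sT(X_k)\,e^\theta\psi_2
&=Ka\int_S\Bigl(e+\frac{\gamma_1^2}2\Bigr)\cdot\int_S\gamma_2\overline\sigma
=Kka^2w\,(1+abw).
\end{aligned}
\end{equation}
For $k\ge2$ these cannot both vanish. By Corollary \ref{necessary}, $X_k$ has no
deformation.

\medskip
{\bf 3. Cohomology of the structure sheaf.} The torus $(\R/\Z)^2$ acts on $X_k$
preserving $\Omega$, and its orbits are complex curves. This makes
$X_k\to\mathcal Y$ a holomorphic principal elliptic bundle, so the first direct
image of $\OO$ is trivial. The map $\mathcal Y\to\C/\Lambda$ is holomorphic, and
its fibres are products of two K3 surfaces. For this map the first direct image
of $\OO$ is zero. The second is trivial of rank two, being dual to the bundle
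with frame $\sigma_1,\sigma_2$. Hence $h^{0,1}(\mathcal Y)=1$ and
$h^{0,2}(\mathcal Y)=2$, and so
$$
h^{0,1}(X_k)\le2,\qquad h^{0,2}(X_k)\le3 .
$$

The closed forms $d\overline z$ and $dy$ have independent images in
$H^1(X_k,\OO)$: the first comes from a nonzero class on $\mathcal Y$, and the
second is nonzero on the elliptic fibres. So (\ref{adm}) is surjective for
$i=1$.

The $(0,2)$-forms $\overline\sigma_2$, $\overline\sigma_1$,
$d\overline z\wedge\overline\eta$ are $\dbar$-closed. Pair them with the closed
forms $\psi_1$, $\psi_2$, $\overline\Omega^2$ by
$(o,\psi)\mapsto\int\Omega^3\wedge o\wedge\psi$. The resulting matrix is
triangular with nonzero diagonal entries. Therefore $h^{0,2}(X_k)=3$, condition
(\ref{S}) holds, and $\psi_1$, $\psi_2$, $\overline\Omega^2$ span
$H^4(X_k,\OO)$. Only two of the forms (\ref{basis}) have a nonzero
$(0,2)$-part, so (\ref{adm}) is not surjective for $i=2$.

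\medskip
{\bf 4. Existence for $k=1$.} Take
$$
\theta=\hbar^{-1}\Omega-\hbar w^{-1}\overline\Omega+t\,d\overline z\wedge dy,
\qquad t\in\C[[\hbar]].
$$
Both integrals (\ref{two}) vanish. The integral
$\int\sT(X_1)\,e^\theta\,\overline\Omega^2$ has the form $I_0+tI_1$ with
$I_0,I_1\in\hbar^{-3}\C[[\hbar]]$. The coefficient of $\hbar^{-3}$ in $I_1$ is
$\frac16\int\Omega^3\wedge d\overline z\wedge dy\wedge\overline\Omega^2\ne0$. So
we can take $t=-I_0/I_1$ and apply Corollary \ref{test}. \qed

\noindent\emph{Proof of Theorem \ref{none}(b).} For $n=3$ take $X_2$. For $n>3$
take the product of $X_2$ with $n-3$ K3 surfaces. Its second cohomology is the
sum of those of the factors. Pair $\sT\,e^\theta$ with the product of $\psi_j$
and the conjugate symplectic forms of the K3 factors. Each K3 factor multiplies
the integrals (\ref{two}) by $\int_S\theta\,\overline\omega_S$, which is nonzero
because it has a pole at $\hbar=0$. So the two integrals again cannot both
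vanish, and Corollary \ref{necessary} excludes every $\theta$. \qed

\end{document}
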